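\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\Ex}{\mathbf{E}}

\title{Why fractional cascading costs $\log\log n$ per catalog\\ once the catalogs can change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that dynamic fractional cascading in the pointer model needs $\Omega(\log n+h\log\log n)$ time to search a path of $h$ catalogs (given polylogarithmic amortized update time, and for every $h$ that is at most polylogarithmic). This matches the structure of Mehlhorn and N\"aher [Algorithmica 5:215--241 (1990)]. It closes the gap left by Afshani [SODA 2021], who proved $\Omega(\log n\sqrt{\log\log n})$ for paths of logarithmic length. Informally, the updates can hide $\Omega(\log\log n)$ bits in each of $\Omega(h)$ catalogs, and a search must spell these bits out at a rate of $O(1)$ bits per pointer followed. This way of counting comes from Iacono's lower bound for decrease-key in heaps. The bound allows arbitrary augmented data and arbitrary indegree. It also applies to insertion-only structures with worst-case update bounds, and to dynamic rectangle stabbing in the plane.
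\end{abstract}

\begin{table}[h]
\centering\footnotesize
\begin{tabular}{c|ccc}
 & Static & Insertions only, & Insertions and deletions,\\
 & & worst-case updates & amortized updates\\ \hline\hline
Upper bound & $O(\log n)$ & $O(\log n\log\log n)$ & $O(\log n\log\log n)$\\
 & \cite{CG86} & \cite{DR91} & \cite{MN90}\\ \hline
Trivial lower bound & $\Omega(\log n)$ & $\Omega(\log n)$ & $\Omega(\log n)$\\
Afshani's bound \cite{Afs21} & Does not apply & $\Omega(\log n\sqrt{\log\log n})$ & $\Omega(\log n\sqrt{\log\log n})$\\
This paper & Does not apply & $\Omega(\log n\log\log n)$ & $\Omega(\log n\log\log n)$
\end{tabular}
\caption{Time to search a path of $\Theta(\log n)$ catalogs in the pointer model, when updates take polylogarithmic time.}
\label{t:one}
\end{table}

\section{Introduction}

Many geometric data structures answer a query by looking up one key in a number of sorted lists. Chazelle and Guibas \cite{CG86} showed that only the first lookup needs a binary search. If the lists, called \emph{catalogs}, sit at the vertices of a graph of bounded degree and hold $n$ items in total, then a key can be located in $h$ connected catalogs in time $O(\log n+h)$. Their technique, \emph{fractional cascading}, is the standard way to remove a logarithmic factor from a search in a range tree or a segment tree.

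The technique is slower when the catalogs change. Mehlhorn and N\"aher \cite{MN90} support insertions and deletions in $O(\log n)$ amortized time, with a search time of $O(\log n+h\log\log n)$. Dietz and Raman \cite{DR91} removed the amortization. The factor $\log\log n$ can be avoided if there are only insertions and their cost is amortized. Whether it is needed in general has remained open.

The factor comes from solving a union-split-find problem in each catalog, and Mehlhorn, N\"aher and Alt \cite{MNA88} proved that this problem costs $\Omega(\log\log n)$ in the pointer model. That does not settle the question, since a structure might share work among the $h$ catalogs. Afshani \cite{Afs21} was the first to limit such sharing. He proved that a path of length $O(\log n)$ can require $\Omega(\log n\sqrt{\log\log n})$ time. We know of no later improvement.

We prove the lower bound $\Omega(\log n+h\log\log n)$. Thus the search time of Mehlhorn and N\"aher is optimal in the pointer model, even if updates may take any polylogarithmic time. For $h\le\frac12\log n$ this holds already for root-to-leaf paths in a complete binary tree. Table~\ref{t:one} compares the bounds.

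The idea is taken from a lower bound for heaps. Iacono \cite{Iac13} showed that decrease-key is slow in a class of pointer-based heaps, and Iacono and \"Ozkan \cite{IO14} made the bound tight. Their adversary keeps a set of operation sequences on which the algorithm has made the same pointer moves, and calls the logarithm of its size the \emph{distinctness}. A choice among polylogarithmically many alternatives adds $\Theta(\log\log n)$ to the distinctness, a pointer move removes $O(1)$, and a structural argument shows that little distinctness can remain. Hence there must be many pointer moves.

We follow the same three steps, but the second is no longer automatic. The memory is now an arbitrary graph. A recently written pointer can lead to any one of a huge number of structures that were prepared in advance, so following it can convey many bits about the adversary's choices. Most of our work goes into arranging the updates so that such pointers are paid for by other pointer moves.

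The problem is defined in \S\ref{s:adt} and the model in \S\ref{s:model}. In \S\ref{s:afshani} we say which parts of the argument come from earlier work on pointer machines. The lower bound is proved in \S\ref{s:lb} and applied to rectangle stabbing in \S\ref{s:stab}. Open questions are in \S\ref{s:comments}.

\section{The fractional cascading abstract data type}\label{s:adt}

A graph $G$ of bounded degree and a capacity $n$ are fixed. Each vertex has a catalog, which is initially empty. The catalogs never hold more than $n$ items in total. The operations are:

\begin{itemize}
\item \textsc{Insert}$(v,y)$: Adds a new item with key $y$ to the catalog of $v$.
\item \textsc{Delete}$(e)$: Removes the item $e$ from its catalog.
\item \textsc{Search}$(P,y)$: For each vertex of the connected subgraph $P$, reports the item of its catalog with the largest key that is at most $y$, if there is one. The reported items are the \emph{answers}.
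\end{itemize}

The first two operations are the \emph{updates}. A structure is \emph{fully dynamic} if it supports both, and \emph{incremental} if it supports \textsc{Insert}. In our lower bound $P$ is always a path. All logarithms are binary.

\section{The pointer model}\label{s:model}

\subsection{Structure and terminology}

The memory is a finite set of \emph{cells} with fixed addresses, one of which is the \emph{root}. A cell holds at most one item and two pointers, each of which is null or leads to a cell. It may also hold any amount of other data, and any number of pointers may lead to it. Items are indivisible. An item can be copied into many cells, but it cannot appear in the memory before it is inserted. To \emph{write} a cell is to create or modify it. Cells can be abandoned and reused, but are never destroyed.

A cell \emph{reaches} another cell \emph{within $r$ steps} if a path of at most $r$ pointers leads from the first to the second. It reaches an item if it reaches a cell that holds the item.

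\begin{obs}\label{o:ball}
A cell reaches fewer than $2^{r+1}$ cells, and fewer than $2^{r+1}$ items, within $r$ steps.
\end{obs}

\subsection{The cost of an operation}

The cost of an update is the number of cells it writes. Finding these cells is free. The cost of a search is the number of nodes in a smallest tree of pointers that starts at the root and contains, for each answer, a cell holding it. We fix one such tree and call it the \emph{search tree}. Deciding which pointers to follow is free.

Structures are deterministic. A structure has \emph{worst-case update time} $U$ if its initial memory has at most $Un$ cells and each update costs at most $U$. It has \emph{amortized update time} $U$ if the size of its initial memory plus the cost of its first $k$ updates is always at most $U(n+k)$. We take $U$ to be a positive integer.

Allowing a constant number of items and pointers per cell changes only the constants. Handing the search a pointer to each vertex of $P$ does not help either. All of our paths start at one vertex, so a copy of $G$ in the initial memory supplies these pointers at a cost of $O(|P|)$.

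\section{Afshani's bound}\label{s:afshani}

Our setting is that of \cite{Afs21}, and the two arguments have several ingredients in common.

\begin{itemize}
\item An item is viewed as the region of queries that report it, and one bounds the measure of the queries that a small piece of memory can serve. This comes from the static lower bounds of Chazelle \cite{Cha90} and of Afshani, Arge and Larsen \cite{AAL12}.
\item The updates are grouped into epochs of geometrically decreasing size, as in the chronogram method of Fredman and Saks \cite{FS89}.
\item Deletions serve only to turn an amortized bound into a worst-case one. This use of deletions is also in \cite{Afs21}. Lemma~\ref{l:writes} proves the form that we need.
\end{itemize}

The new ingredients are the arrangement of the epochs into $\Theta(\log\log n)$ scales, and an accounting in the style of \cite{Iac13} under which the costs of the scales add up.

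\section{Lower bound}\label{s:lb}

\subsection{Statement of result}

\begin{theorem}\label{t:main}
Fix $c\ge1$, let $n$ be sufficiently large, and let $U,h\le\log^c n$. There is a graph $G$ with maximum degree at most four and at most $n$ vertices for which the following holds. If a pointer-model structure for $G$ is fully dynamic with amortized update time $U$, or incremental with worst-case update time $U$, then some search along a path of length $h$ costs
\[
\Omega(\log n+h\log\log n).
\]
If $h\le\frac12\log n$, then $G$ is the complete binary tree of height $h$ and the path goes from its root to a leaf.
\end{theorem}

Constants hidden in asymptotic notation depend only on $c$. Let $N=\lfloor\log n\rfloor$. The term $\Omega(\log n)$ follows from Observation~\ref{o:ball} after inserting $n$ items into one catalog. This proves the theorem for $h<N^{3/4}$. From now on $h\ge N^{3/4}$, a structure as in the theorem is fixed, and the goal is the bound $\Omega(h\log\log n)$.

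\subsection{Overview of proof}

The graph is layered, and a query visits one catalog in each layer. The adversary's updates are organized as follows.

\begin{description}
\item[Fill.] To fill a layer is to insert evenly spaced keys into all of its catalogs. Each filled layer contributes one answer to every query.
\item[Epoch.] An epoch fills several layers. Each epoch puts fewer items in a layer than the previous epoch did, by a polylogarithmic factor.
\item[Scale.] Scale $i$ consists of the epochs $2^i,\ldots,2^{i+1}-1$. There are $\Theta(\log N)$ scales.
\item[Window.] Each scale divides the layers into intervals called windows. Windows double in length from one scale to the next.
\item[Slot.] A slot is a window together with an epoch of its scale. For each slot the adversary fills one random layer of the window. There are $\Theta(h)$ slots, and each choice has $\Omega(\log N)$ bits of entropy.
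\end{description}

Suppose that a random query has a small search tree. We write down parts of this tree in a \emph{transcript}, using $O(1)$ bits per node. We then show that, for most slots, the transcript narrows the adversary's choice to a short list. So the transcript must have $\Omega(h\log N)$ bits.

The reader of a transcript knows the memory as it was before the epoch in question, and can follow old pointers by itself. Below a newer pointer it must be told an address. A full address would cost about $N$ bits. However, given the query, a cell close to an answer of scale $i$ can be named with $O(2^i\log N)$ bits. We name a cell only when that many previously unused tree nodes can pay for it, and larger windows inherit the names from smaller ones.

The updates are defined in \S\ref{s:tiles}--\ref{s:epochs}. In \S\ref{s:typical} we discard a small fraction of the queries, and in \S\ref{s:rank} a small fraction of the answers. Transcripts are built in \S\ref{s:trans} and read in \S\ref{s:lists}. The accounting is in \S\ref{s:dist}--\ref{s:together}.

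\subsection{Tiles: definitions and useful facts}\label{s:tiles}

Let $s=\lfloor N/2\rfloor$. The graph $G$ has layers $0,\ldots,h$. The vertices of layer $d$ are the binary strings of length $\min(d,s)$. A string $x\in\{0,1\}^h$ defines the path whose vertex in layer $d$ consists of the last $\min(d,s)$ bits of $x_1\cdots x_d$. The edges of $G$ are those used by these paths. This graph has degree at most four and at most $(h+1)2^s\le n$ vertices. It is a complete binary tree if $h\le s$.

A \emph{query} is a pair $q=(x,y)$, where $x$ is such a path and $y$ is an $N$-bit key. The \emph{measure} of a set of queries is its probability under the uniform distribution.

Let $s\le\ell\le N$. To \emph{fill layer $d$ at level $\ell$} is to insert, into every catalog of that layer, all $N$-bit keys that are zero after their first $\ell-\min(d,s)$ bits. This takes $2^\ell$ insertions. No layer will be filled twice. The \emph{tile} of an item inserted in this way is the set of queries for which it is an answer.

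\begin{obs}\label{o:tile}
A tile of level $\ell$ has measure $2^{-\ell}$. Two tiles of levels at least $\ell$, from layers $d<d'$, intersect in a set of measure at most $2^{-\ell-\min(d'-d,s)}$.
\end{obs}

Indeed, a tile of level $\ell$ and layer $d$ is defined by fixing $\ell$ bits of the query, none of them among $x_{d+1},\ldots,x_h$. A tile of layer $d'$ fixes $\min(d'-d,s)$ of these further bits.

\subsection{Epochs}\label{s:epochs}

\subsubsection{Parameters}

Set
\[
b=\lceil 5\log(U+N+h)\rceil,\qquad g=6b,\qquad \ell_t=N-tg,\qquad \Delta_i=2^{i+1}g .
\]
Thus $5\log N\le b=O(\log N)$. The \emph{scales} are the integers $i$ from $i_0=\lceil\frac14\log N\rceil$ to $i_1=\lfloor\frac12\log N\rfloor$. The \emph{epochs} are numbered $0,1,\ldots,2^{i_1+1}-1$. Epoch $t$ has scale $i$ if $2^i\le t<2^{i+1}$. Epochs before $2^{i_0}$ have no scale and fill no layers. Since $\Delta_{i_1}=O(\sqrt N\log N)$, every epoch $t$ of scale $i$ satisfies
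\[
\ell_t\ge N-\Delta_i\ge 3N/4\qquad\text{and}\qquad 2g\le\Delta_i\le s/4 .
\]

Let $h'$ be the largest multiple of $12\Delta_{i_1}$ that is at most $h$. As $h\ge N^{3/4}$, we have $h'\ge h/2$. The \emph{windows} of scale $i$ are obtained by cutting the layers $0,\ldots,h'-1$ into consecutive intervals of length $12\Delta_i$. A window of scale $i>i_0$ is the union of two windows of scale $i-1$, its \emph{children}.

The \emph{candidates} of a window of scale $i$ are the $2^{i+3}$ layers in its middle third that are congruent to $i$ modulo $g$. Since $i_1<g$, no layer is a candidate of two windows. Two candidates of the same scale differ by at least $g$.

A \emph{slot} is a pair $(\omega,t)$ of a window and an epoch of the same scale. Each scale has $h'/(24g)$ slots, so the number of slots is
\[
m=(i_1-i_0+1)\frac{h'}{24g}=\Theta(h),\qquad\text{and } m\le h.
\]

\subsubsection{The adversary}

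Epoch $0$ creates the initial memory. In an epoch $t$ of scale $i$, the adversary does the following independently for each window $\omega$ of scale $i$. It picks a layer $d_{\omega,t}$ uniformly among the candidates of $\omega$ that have not been filled, and fills it at level $\ell_t$. The number of possibilities is
\[
D_t=2^{i+3}-(t-2^i)\ge 2^{i_0}.
\]
The fills of epoch $t$ insert at most $h2^{\ell_t}$ items, and all fills together insert fewer than $n$. At the end, every query has exactly one answer for each slot.

Let $A_t$ be the tuple of choices made in epoch $t$, let $A_{<t}$ be the choices made before it, and let $A$ be the entire \emph{history} of choices.

\subsubsection{Draining}

If the update bound is amortized, each epoch ends with one more step. An \emph{excursion} is a finite sequence of updates that respects the capacity, inserts some new items, and deletes exactly those items. For an integer $\rho>U$, its \emph{$\rho$-excess} is its cost minus $\rho$ times its length.

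From any given state, the excesses are integers and are bounded above, because of the amortized bound. So some excursion has maximum excess. This maximum is nonnegative, since an excursion may be empty. To \emph{$\rho$-drain} the structure is to perform such an excursion, chosen by a fixed rule. Afterwards no excursion has positive $\rho$-excess, because the concatenation of two excursions is an excursion.

In the amortized case, epoch $t$ ends with a $(U+t+1)$-drain. The temporary items of a drain have no tiles and play no further role.

\begin{lemma}\label{l:writes}
In every history, epoch $t$ writes at most $2^{b+\ell_t}$ cells. Consequently the memory never has more than $2^{b+N+1}$ cells.
\end{lemma}

\begin{proof}
With worst-case update time $U$, epoch $0$ writes at most $Un\le 2U2^N$ cells, and epoch $t\ge1$ writes at most $Uh2^{\ell_t}$.

Now suppose that the bound is amortized. Let $\lambda$ be the length of the drain of epoch $t$, and let $\rho=U+t$. The drain has nonnegative excess, so it costs at least $(\rho+1)\lambda$.

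Epoch $0$ costs at most $U(n+\lambda)$. Hence $\lambda\le Un$, and the epoch costs at most $U(U+1)n$.

For $t\ge1$, let $k\le h2^{\ell_t}$ be the number of items in the fills of the epoch. The epoch, followed by the deletion of these $k$ items, would be an excursion from a state that has just been $\rho$-drained. So the epoch costs at most $\rho(2k+\lambda)$. Hence $\lambda\le2\rho k$, and the epoch costs at most $2\rho(\rho+1)k$.

In all cases the first claim follows from $\rho\le U+N$ and $2^b\ge(U+N+h)^5$. The second follows by summing a geometric series.
\end{proof}

Let $M_t$ be the memory at the end of epoch $t$, and let $M$ be the final memory. The memory $M_{t-1}$ is a function of $A_{<t}$. The \emph{stamp} of a cell is the last epoch in which it is written. A cell with stamp at most $t$ has the same contents in $M_t$ as in $M$.

\subsection{Typical queries}\label{s:typical}

Fix a history $A$. An \emph{option} is a pair $(t,d)$ such that $d$ is one of the $D_t$ possibilities for some slot $(\omega,t)$. Let $M_t^d$ be the memory that would result from epoch $t$ if $d_{\omega,t}$ were replaced by $d$ and all other choices were kept. Let $W_t^d$ be the set of cells that this version of the epoch would write. Lemma~\ref{l:writes} applies to every history, so $|W_t^d|\le2^{b+\ell_t}$.

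Given a query $q$, a cell is \emph{ready} for the option $(t,d)$ if it belongs to $W_t^d$ and, in $M_t^d$, it reaches the answer to $q$ in layer $d$ within $b$ steps.

For an epoch $t$ of scale $i$, let $C_t(q)$ be the set of cells that, in $M_t$, reach an answer to $q$ of epoch $t$ within $\Delta_i$ steps.

\begin{definition}\label{d:typical}
A query $q$ is \emph{typical} for $A$ if all of the following hold.
\begin{enumerate}
\item[(a)] If a cell with stamp $t'$ reaches an answer of epoch $t$ within $r$ steps in $M$, then $\ell_{t'}+r>\ell_t-2b$.
\item[(b)] The root reaches no answer within $\Delta_{i_1}$ steps in $M$.
\item[(c)] If a cell reaches two answers of scales at most $i$ within $\Delta_i$ steps in $M$, then their layers differ by less than $4\Delta_i$.
\item[(d)] Every epoch $t$ of scale $i$ has $|C_t(q)|\le2^{3\Delta_i}$.
\item[(e)] No cell is ready for two different options.
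\item[(f)] If a cell reaches, within $2b$ steps in $M_{t-1}$, a cell that is ready for an option $(t,d)$, then the first cell has stamp at most $t$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:typical}
For every history, the queries that are not typical have measure $O(1/N)$.
\end{lemma}

\begin{proof}
None of the memories involved depends on $q$. In each case we multiply a number of cells (Lemma~\ref{l:writes}), a number of items or pairs of items per cell (Observation~\ref{o:ball}), and the measure of a tile or of an intersection of two tiles (Observation~\ref{o:tile}).

(a) Fix $t$ and $t'$ with $r=\ell_t-\ell_{t'}-2b\ge0$. The violating queries have measure at most
$2^{b+\ell_{t'}}\cdot2^{r+1}\cdot2^{-\ell_t}=2^{1-b}$.

(b) The measure is at most $2^{\Delta_{i_1}+1}\cdot2^{-3N/4}$.

(c) Fix $i$. The measure is at most
$2^{b+N+1}\cdot2^{2\Delta_i+2}\cdot2^{-(N-\Delta_i)-4\Delta_i}=2^{b+3-\Delta_i}$.

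(d) Fix $t$. The average of $|C_t(q)|$ is at most $2^{b+N+1}\cdot2^{\Delta_i+1}\cdot2^{-(N-\Delta_i)}$. By Markov's inequality the measure is at most $2^{b+2-\Delta_i}$.

(e) Fix two options $(t,d)$ and $(t',d')$. If $t<t'$, count the cells of $W_{t'}^{d'}$ and the items of layer $d$ that they reach in $M_t^d$. The measure is at most
$2^{b+\ell_t-g}\cdot2^{b+1}\cdot2^{-\ell_t}=2^{1-4b}$.
If $t=t'$, then $|d-d'|\ge g$. Count the cells of $W_t^d$, and for each the pairs consisting of an item of layer $d$ that it reaches in $M_t^d$ and an item of layer $d'$ that it reaches in $M_t^{d'}$. The measure is at most
$2^{b+\ell_t}\cdot2^{2b+2}\cdot2^{-\ell_t-g}=2^{2-3b}$.

(f) Fix $(t,d)$. At most $2^{b+\ell_t-g+1}$ cells have stamp greater than $t$. Take up to $2b$ steps from one of them in $M_{t-1}$, and then up to $b$ steps in $M_t^d$. The measure is at most
$2^{b+\ell_t-g+1}\cdot2^{2b+1}\cdot2^{b+1}\cdot2^{-\ell_t}=2^{3-2b}$.

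Each of these bounds is at most $2^{3-b}\le8(N+h)^{-5}$, and there are $O((N+h)^4)$ cases in total.
\end{proof}

Set
\[
T=\frac{m\log N}{400}.
\]
Call a pair $(A,q)$ \emph{good} if $q$ is typical for $A$ and the search tree of $q$ in $M$ has at most $T$ nodes. We will show that fewer than a third of all pairs are good. In \S\ref{s:rank}--\ref{s:lists} a good pair is fixed, and the letters (a)--(f) refer to Definition~\ref{d:typical}.

\subsection{Tracks and ranks}\label{s:rank}

We identify each answer with one node of the search tree that holds it. Distances between nodes are measured in the tree. The \emph{track} of an answer $z$ of scale $i$ consists of $z$ and its $\Delta_i$ nearest proper ancestors. These exist by (b).

\begin{lemma}\label{l:track}
Let $z$ be the answer for the slot $(\omega,t)$.
\begin{enumerate}
\item The stamp of $z$ is $t$, and every ancestor within distance $b$ of $z$ has stamp at most $t$.
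\item If the track of $z$ meets the track of the answer for a slot $(\omega',t')$ with $t'\le t$, then $\omega'\subseteq\omega$. In particular, different answers of one epoch have disjoint tracks.
\end{enumerate}
\end{lemma}

\begin{proof}
The item in $z$ was inserted in epoch $t$, so the stamp of $z$ is at least $t$. If $z$ or an ancestor within distance $b$ had stamp greater than $t$, then (a) would give $\ell_t-g+b>\ell_t-2b$, which is false.

For the second part, let $i$ be the scale of $t$. By (c), the layers of the two answers differ by less than $4\Delta_i$. The layer of $z$ is in the middle third of $\omega$, so the other layer is in $\omega$ too. Thus $\omega'$ meets $\omega$. Its scale is at most $i$, so it is contained in $\omega$.
\end{proof}

An answer $z$ of epoch $t$ is \emph{expensive} if some node of its track, at distance at least $b$ from $z$, has stamp at least $t$. Otherwise it is \emph{cheap}. Thus a cheap answer is approached along pointers that were in place before its epoch began, except for the last few steps.

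\begin{lemma}\label{l:expensive}
At most $T/b$ answers are expensive.
\end{lemma}

\begin{proof}
Define the \emph{rank} of a node $v$ to be the minimum of $\ell_{\mathrm{stamp}(u)}+\mathrm{dist}(u,v)$ over all ancestors $u$ of $v$, including $v$ itself. The rank of a child exceeds that of its parent by at most one. By (a), an answer of epoch $t$ has rank greater than $\ell_t-2b$.

Let $z$ be an expensive answer of epoch $t$. We claim that at least $b$ nodes of its track have ranks in the open interval $(\ell_t-3b,\ \ell_t+b)$. Let $u$ be a node that makes $z$ expensive. The rank of $u$ is at most $\ell_t$. If every node on the path from $u$ to $z$ has rank greater than $\ell_t-3b$, then the first $b$ nodes of this path prove the claim. Otherwise the rank climbs along this path from at most $\ell_t-3b$ to more than $\ell_t-2b$. It then takes each of the $b$ values $\ell_t-3b+1,\ldots,\ell_t-2b$, which again proves the claim.

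Charge $z$ to these $b$ nodes. The intervals of different epochs are disjoint because $g=6b$, and the tracks within one epoch are disjoint by Lemma~\ref{l:track}. So no node is charged twice.
\end{proof}

\subsection{Transcripts}\label{s:trans}

\subsubsection{Marks}

Some residue modulo $b$ is the residue of the depth of at most $T/b$ nodes of the search tree. Fix the least such residue, and call these nodes \emph{marks}. The \emph{crown} of a mark consists of the mark and its descendants at distance less than $2b$. Each node is in at most two crowns, so the sizes of the crowns sum to at most $2T$.

The \emph{chain} of an answer $z$ of scale $i$ consists of the marks on its track at distance at least $b$ from $z$. It has at least $\Delta_i/b-1\ge\Delta_i/(2b)$ marks. The lowest of them is the \emph{foot} of $z$, and $z$ lies in the crown of its foot.

\subsubsection{Records}

A \emph{record} for a mark $w$ contains:
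\begin{itemize}
\item the \emph{name} of $w$, which is its preorder number in the search tree;
\item the shape of the crown of $w$, which says for each node which of its two pointers lead to children in the crown;
\item a positive integer $\tau$, called the \emph{date};
\item a \emph{recipe} for the address of $w$.
\end{itemize}
There are two kinds of recipe. A \emph{relative} recipe gives the name of the mark $b$ steps above $w$, and the $b$ pointer choices that lead from there to $w$. These choices are to be followed in $M_{\tau-1}$. An \emph{absolute} recipe gives the position of $w$ in the set $C_{\tau-1}(q)$, ordered by address.

To create the records, process the cheap answers in order of their epochs. Let $z$ be the cheap answer for the slot $(\omega,t)$.

\begin{description}
\item[Some mark of the chain of $z$ already has a record.] Take the lowest such mark. Give each mark below it in the chain a record with date $t$ and a relative recipe. We say that $z$ is \emph{covered}.
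\item[No mark of the chain of $z$ has a record.] Give every mark of the chain a record with date $t+1$. The highest one gets an absolute recipe and the others get relative recipes. We say that $z$ is a \emph{founder}.
\end{description}

In both cases the new records \emph{belong} to $\omega$. No mark gets two records. Let $\sigma_\omega$ be the list of records that belong to $\omega$. The \emph{transcript} $\Xi_\omega$ of $\omega$ is the tuple of the lists $\sigma_{\omega'}$ over all windows $\omega'\subseteq\omega$.

\begin{lemma}\label{l:resolve}
Let $(\omega,t)$ be a slot. From $q$, $A_{<t}$ and $\Xi_\omega$ one can compute the address of every mark that has a record of date at most $t$ in $\Xi_\omega$. If the answer for $(\omega,t)$ is covered, then its foot is such a mark.
\end{lemma}

\begin{proof}
Consider the records created for a cheap answer $z$ with slot $(\omega',t')$. The nodes from the top of its chain down to its foot have stamps less than $t'$. Their pointers are therefore the same in $M_{t'-1}$, in $M_{t'}$ and in $M$, so the relative recipes are correct. By Lemma~\ref{l:track} the rest of the track has stamps at most $t'$, so the entire track is a path in $M_{t'}$. Hence the top of the chain is in $C_{t'}(q)$, and the absolute recipe is well defined.

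Suppose that a mark of the chain already had a record when $z$ was processed. By Lemma~\ref{l:track}, that record was created for an answer of an earlier epoch, and belongs to a window contained in $\omega'$. So it is in $\Xi_{\omega'}$ and has date at most $t'$. This proves the claim about the foot. It also shows that each relative recipe in $\Xi_\omega$ refers to a higher mark whose record is in $\Xi_\omega$ and has no later date.

The records of date at most $t$ can therefore be resolved from the top down. This uses only $q$ and the epochs before $t$, which are determined by $A_{<t}$.
\end{proof}

\begin{lemma}\label{l:length}
At least $m-2T/b$ answers are covered. Under a fixed prefix code, the lists $\sigma_\omega$ have total length at most $15T+m$.
\end{lemma}

\begin{proof}
The chains of different founders are disjoint and nonempty, so there are at most $T/b$ founders. With Lemma~\ref{l:expensive} this gives the first claim.

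A name and a date take $b$ bits each, and a relative recipe takes $2b$ bits. One bit announces a record and one gives the kind of its recipe. This is at most $5b$ bits per mark, or $5T$ in total. A crown is written in preorder with two bits per node, which is self-delimiting and takes at most $4T$ bits in total.

By (d), the absolute recipe of a founder of scale $i$ can be written in $3\Delta_i$ bits, and this length is determined by the date. That is at most $6b$ bits for each mark in the founder's chain, or $6T$ in total. Finally, one bit ends each list, and there are at most $m$ windows.
\end{proof}

\subsection{Shortlists}\label{s:lists}

For a slot $(\omega,t)$, let the \emph{context} $Z_{\omega,t}$ consist of $q$, $A_{<t}$, and all choices of epoch $t$ other than $d_{\omega,t}$. We now use the context and the transcript to guess $d_{\omega,t}$.

Take a mark $w$ that has a record of date at most $t$ in $\Xi_\omega$, and a node $v$ of its crown. Start at $w$ and follow, in $M_{t-1}$, the pointer choices that lead from $w$ to $v$ in the crown. If no null pointer is met, call the resulting cell a \emph{probe}. A probe need not be equal to $v$, since pointers may change after epoch $t-1$.

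The \emph{shortlist} $\Lambda_{\omega,t}$ is the set of possibilities $d$ for the slot such that some probe is ready for $(t,d)$. The context determines $M_t^d$ and $W_t^d$ for each such $d$. So, by Lemma~\ref{l:resolve}, the shortlist is a function of $Z_{\omega,t}$ and $\Xi_\omega$.

\begin{lemma}\label{l:inlist}
If the answer for $(\omega,t)$ is covered, then $d_{\omega,t}\in\Lambda_{\omega,t}$.
\end{lemma}

\begin{proof}
Let $z$ be the answer and $w$ its foot. Let $v$ be the first node on the path from $w$ to $z$ with stamp at least $t$. It exists because $z$ has stamp $t$. The nodes before $v$ have the same pointers in $M_{t-1}$ as in $M$, so $v$ is a probe.

Since $z$ is cheap, $v$ is at distance less than $b$ from $z$. By Lemma~\ref{l:track}, the nodes from $v$ to $z$ have stamps at most $t$. So $v$ is written in epoch $t$, and it reaches the answer within $b$ steps in $M_t$. That is, $v$ is ready for $(t,d_{\omega,t})$.
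\end{proof}

\begin{lemma}\label{l:short}
The sizes of all shortlists sum to at most $4bT$.
\end{lemma}

\begin{proof}
Fix a mark $w$ that has a record, and a node $v$ of its crown at distance $k<2b$ from $w$. There are at most $2T$ such pairs. For an epoch $t$ no earlier than the date of the record, let $p_t^0=w,p_t^1,\ldots,p_t^k$ be the cells met when the pointer choices from $w$ to $v$ are followed in $M_{t-1}$. Call $t$ a \emph{hit} if $p_t^k$ exists and is ready for an option of epoch $t$.

Every entry of a shortlist comes from a hit of some pair, and by (e) a hit accounts for at most one entry. So it suffices to show that the pair $(w,v)$ has at most $2b$ hits.

Let $t$ be a hit other than the last, and let $t'$ be the next one. By (e), $p_{t'}^k\ne p_t^k$. Hence some cell $p_t^j$ with $j<k$ has stamp at least $t$. Let $j(t)$ be the least such $j$. By (f), the stamp of $p_t^{j(t)}$ is exactly $t$. So in every later epoch the walk begins with the same cells $p_t^0,\ldots,p_t^{j(t)}$, and all of these have stamps at most $t$. It follows that $j(\cdot)$ is strictly increasing on the hits other than the last. There are thus at most $k+1\le2b$ hits.
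\end{proof}

\subsection{Distinctness}\label{s:dist}

Now let $A$ be the adversary's random history, and let $q$ be an independent uniform query. If $(A,q)$ is not good, define every list $\sigma_\omega$ to be empty. Its shortlists are then empty and none of its answers is covered. With this convention, the length bound of Lemma~\ref{l:length} and the bound of Lemma~\ref{l:short} hold for all pairs.

We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information. Define the \emph{distinctness} of a slot to be
\[
\xi_{\omega,t}=\Ent(d_{\omega,t}\mid Z_{\omega,t},\Xi_\omega).
\]
Like the quantity of that name in \cite{Iac13}, it measures how many choices of the adversary the pointer moves have failed to tell apart. Given only the context, $d_{\omega,t}$ is uniform among $D_t$ possibilities. So the distinctness removed by the transcript is
\[
\log D_t-\xi_{\omega,t}=\Inf(\Xi_\omega;d_{\omega,t}\mid Z_{\omega,t}).
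\]

A record is read at many scales. The next lemma shows that it is nevertheless paid for only once.

\begin{lemma}\label{l:upper}
$\displaystyle\sum_{(\omega,t)}(\log D_t-\xi_{\omega,t})\le15T+m$.
\end{lemma}

\begin{proof}
For a window $\omega$ of scale $i$, let
\[
\alpha_\omega=\Ent(\Xi_\omega\mid q,A_{<2^i}),\qquad
\beta_\omega=\Ent(\Xi_\omega\mid q,A_{<2^{i+1}}).
\]
The tuple $A_t$ consists of $d_{\omega,t}$ and the other choices of epoch $t$. So the chain rule gives
\[
\Inf(\Xi_\omega;d_{\omega,t}\mid Z_{\omega,t})\le\Inf(\Xi_\omega;A_t\mid q,A_{<t}).
\]
Summed over the epochs of scale $i$, the right side telescopes to $\alpha_\omega-\beta_\omega$.

The transcript $\Xi_\omega$ consists of $\sigma_\omega$ and the transcripts of the children of $\omega$, if it has any. The children have scale $i-1$, so subadditivity gives
\[
\alpha_\omega\le\Ent(\sigma_\omega)+\sum_{\omega'\text{ child of }\omega}\beta_{\omega'}.
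\]
Each window has at most one parent, and each $\beta_\omega$ is nonnegative. Summing over all windows therefore gives
$\sum_\omega(\alpha_\omega-\beta_\omega)\le\sum_\omega\Ent(\sigma_\omega)$.
The entropy of $\sigma_\omega$ is at most its expected length under a prefix code, so Lemma~\ref{l:length} completes the proof.
\end{proof}

\begin{lemma}\label{l:lower}
If $(A,q)$ is good with probability $p$, then
\[
\sum_{(\omega,t)}(\log D_t-\xi_{\omega,t})\ge p\left(m-\frac{2T}{b}\right)\frac{\log N}{4}-O(m\log\log N).
\]
\end{lemma}

\begin{proof}
Given the context and the transcript, we can specify $d_{\omega,t}$ by saying whether it is on the shortlist, and then picking it from the shortlist or from all $D_t$ possibilities. Hence
\[
\xi_{\omega,t}\le1+\Ex\log(1+|\Lambda_{\omega,t}|)+\Pr[d_{\omega,t}\notin\Lambda_{\omega,t}]\log D_t .
\]
Since $\log D_t\ge i_0\ge\frac14\log N$, this gives
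\[
\log D_t-\xi_{\omega,t}\ge\Pr[d_{\omega,t}\in\Lambda_{\omega,t}]\,\frac{\log N}{4}-1-\Ex\log(1+|\Lambda_{\omega,t}|).
\]
Sum this over the $m$ slots. By Lemmas~\ref{l:length} and~\ref{l:inlist}, the probabilities sum to at least $p(m-2T/b)$. By Lemma~\ref{l:short} and concavity, every pair $(A,q)$ satisfies
\[
\sum_{(\omega,t)}\log(1+|\Lambda_{\omega,t}|)\le m\log\left(1+\frac{4bT}{m}\right)=O(m\log\log N),
\]
because $4bT/m=O(\log^2N)$.
\end{proof}

\subsection{Putting it together}\label{s:together}

Suppose that $p\ge\frac13$. Since $b\ge5\log N$ and $T=\frac{m\log N}{400}$, we have $m-2T/b\ge\frac35m$. Lemmas~\ref{l:upper} and~\ref{l:lower} then give
\[
\frac{4}{80}\,m\log N-O(m\log\log N)\ \le\ 15T+m\ =\ \frac{3}{80}\,m\log N+m,
\]
which is false for large $n$. So $p<\frac13$. By Lemma~\ref{l:typical}, with probability at least $\frac23-O(1/N)$ the search tree has more than $T$ nodes. As $m=\Theta(h)$, we have $T=\Omega(h\log\log n)$. This proves Theorem~\ref{t:main}. \qed

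\section{Rectangle stabbing}\label{s:stab}

In the \emph{rectangle stabbing} problem the items are axis-parallel rectangles in the plane, and a query must report the $k$ rectangles that contain a given point. A static set can be stored in linear space with query time $O(\log n+k)$ in the pointer model \cite{Cha86}. This query time cannot be kept under fast updates.

\begin{cor}
Consider a pointer-model structure for rectangle stabbing that is fully dynamic with polylogarithmic amortized update time, or incremental with polylogarithmic worst-case update time. Some query that reports $O(\log n)$ rectangles costs $\Omega(\log n\log\log n)$.
\end{cor}

\begin{proof}
Take $h=s$, and read $x$ and $y$ as integers with the most significant bit first. A tile fixes a prefix of $x$ and a prefix of $y$, so it is an axis-parallel rectangle. Let the adversary insert each tile in place of its item, and let excursions insert and delete rectangles. The answers to the point $q$ are then the $m\le h$ tiles that contain it. This description of the answers is the only property of \textsc{Search} used in \S\ref{s:epochs}--\ref{s:together}, so the bound $\Omega(h\log\log n)$ applies.
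\end{proof}

\section{Comments}\label{s:comments}

In the heap bounds of \cite{Iac13,IO14}, the shape of the structure is restricted, and this keeps the information in a pointer move small. Here the shape is unrestricted, and the number of cells plays that role instead. The memory has only about $2^{\Delta_i}$ cells for each tile of a layer of scale $i$, so an address near such an answer is worth only $O(\Delta_i)$ bits. A single scale has $\Theta(h/\log\log n)$ slots and yields only $\Omega(h)$ bits. The factor $\log\log n$ is the number of scales, and Lemma~\ref{l:upper} is what allows them to be added.

Several questions remain.

\begin{itemize}
\item The proof needs $U$ and $h$ to be polylogarithmic, since otherwise there are too few slots. What is the tradeoff for larger update times, and what happens for much longer paths?
\item We bound the cost of one search that follows the updates. Does the bound still hold for the amortized search time, if searches may reorganize the memory?
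\item We considered deterministic structures. The draining step depends on the state of the structure, so it does not directly apply to a randomized structure that faces an oblivious adversary and has an expected amortized update bound. Can such a structure do better?
\end{itemize}

\end{document}
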